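\documentclass{article}

\usepackage{amsmath,amssymb}

\title{Decidability of rings of analytic functions on the line\thanks{Keywords:
decidability, quantifier elimination, Hilbert's tenth problem, real analytic
function, Nash function, semi-algebraic function.\hfill\break
MSC classes: 03B25, 03C10, 12L05, 14P20, 26E05.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{fact}[subsection]{Fact}
\newenvironment{rem}%
   {\refstepcounter{subsection}\medbreak\noindent{\bf Remark \thesubsection\space}}%
   {\par\medbreak}
\newenvironment{exmp}%
   {\refstepcounter{subsection}\medbreak\noindent{\bf Example \thesubsection\space}}%
   {\par\medbreak}
\newenvironment{proof}[1][Proof]%
   {\medbreak\noindent{\it #1:\space}}%
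   {\par\noindent\vrule height 5pt width 5pt depth 0pt\smallbreak}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}^1(\RR)}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\Col}{{\rm Col}}
\newcommand{\tr}[1]{[\![#1]\!]}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\sgn}{sign}

\begin{document}

\maketitle

\begin{abstract}
R.~Robinson and Cherlin showed, respectively, that the ring of entire
functions and the ring of continuous functions on $\RR$ are undecidable.
We prove that the ring of real analytic functions on $\RR$ is
decidable, even with a constant for the variable. In particular
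Hilbert's tenth problem for this ring has a positive solution, and the
field of meromorphic functions on the line is decidable. The same holds
on a segment and on the circle, and for Nash functions.

We also prove that the ring of continuous semi-algebraic functions on a
curve over a real closed field is decidable. This settles the one
dimension not covered by the known undecidability results. The proofs
resemble in outline the method of signatures that
Darni\`ere developed for scaled lattices.
\end{abstract}

\section{Introduction}

The subject of this paper is the decision problem for two families of
rings of functions.

\begin{exmp}\label{ex:an}
Let $X$ be the line $\RR$, the segment $[0,1]$ or the circle
$\PP=\RR\cup\{\infty\}$, with coordinate $z$. We write $\cO(X)$ for the
ring of {\bf real analytic functions} on $X$. These are given by a
convergent power series near every point, end points included. Those
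which are algebraic over $\RR(z)$ form the subring $\cN(X)$ of
{\bf Nash functions}. Both rings are considered in the language $\cL_X$
of rings, with a constant for each element of $\QQ(z)$ that has no pole
on $X$.
\end{exmp}

\begin{exmp}\label{ex:sa}
Let $R$ be a real closed field and $X\subseteq R^m$ a semi-algebraic
set. We write $\cC(X)$ for the ring of continuous semi-algebraic
functions from $X$ to $R$, considered in the language of rings.
\end{exmp}

Rings of functions of one variable are usually undecidable. This is the
case for polynomials and for entire functions \cite{Rob51}, and for all
continuous functions on the line \cite{Che80}. Over $\RR[z]$ and
$\RR(z)$ even Hilbert's tenth problem, with coefficients in $\ZZ[z]$, is
unsolvable \cite{Den78}. The classical exception is local: the ring of
convergent power series is decidable, by the Ax--Kochen--Ershov theorem
(see \cite{Koc75}).

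For $D\subseteq\CC$ let $\cH(D)$ be the ring of functions holomorphic
near $D$. The decision problems for such rings are surveyed in
\cite{PZ00}. The undecidability proofs start from a definition of the
constants, which Huuskonen \cite{Huu94} obtained for every plane domain.
Arcs and circles lie between the case of a point and that of a domain.
As far as we know, neither the full theory nor Hilbert's tenth problem
had been settled for them, or for the real rings of
Example~\ref{ex:an}. We settle both.

\begin{thm}\label{thm:an}
For $X=\RR$, $[0,1]$ or $\PP$, the $\cL_X$-theories of $\cO(X)$ and of
$\cN(X)$ are decidable.
\end{thm}

The ring $\cC(X)$ is undecidable as soon as $\dim X\geq2$, because its
lattice of zero sets already is \cite{Grz51,Tre17}. Darni\`ere and
Tressl \cite{DT20} proved that its $p$-adic analogue is undecidable even
for the line. Real curves were the remaining case. The closest result
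that we know is due to Palomino Piepenborn \cite{Pal}, who obtained
decidability for $\cC(X)$ as a lattice-ordered module, where two
variables cannot be multiplied. We treat the ring itself.

\begin{thm}\label{thm:sa}
If $X$ is a semi-algebraic set of dimension at most $1$ over a real
closed field, then the ring $\cC(X)$ is decidable.
\end{thm}

The plan of the proofs resembles that of Darni\`ere's work on lattices of closed
sets \cite{Dar06,Dar19}. He separates closed sets into components of
pure dimension, so that finitely many of them give only a finite
configuration. He then reduces all extensions to primitive ones, of two
kinds, and records each of these by a signature. Elimination of
quantifiers follows once every formally admissible signature is shown to
be realized. We use his terms for analogous steps, with functions in place of closed
sets.

Section~\ref{sec:notation} collects the classical results that we use.
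In Section~\ref{sec:finite} we show that a tuple of functions, examined
through finitely many conditions on its germs, cuts $X$ into finitely
many pieces, and that the one-dimensional pieces are described by signs
alone. Signatures are defined in Section~\ref{sec:signatures}. They are
realized in Section~\ref{sec:primitive}, by algebraic continuation for
the first kind and by approximation for the second.
Section~\ref{sec:elim} contains the elimination theorem and the proof of
Theorem~\ref{thm:an}. Theorem~\ref{thm:sa} is proved in
Section~\ref{sec:sa}.

\begin{rem}
Our elimination theorem reduces a formula to a statement about the sets
of points where certain local conditions hold. This form is due to
Feferman and Vaught \cite{FV59}. It was used for sheaves by Macintyre
\cite{Mac73}, for the algebraic integers by van den Dries \cite{vdD88},
and for lattice-ordered groups of functions by Shen and Weispfenning
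(see \cite{SW26}), whose method is adapted in \cite{Pal}. The difficulty
with $\cO(X)$ is that it is a domain over a connected space, with neither
idempotents nor lattice operations to patch local solutions. What
replaces them is Thom's lemma, built into the signatures.
\end{rem}

\section{Notation and definitions}
\label{sec:notation}

Unless otherwise stated, $X$ is one of the three spaces of
Example~\ref{ex:an} and $A$ is $\cO(X)$ or $\cN(X)$. Nash functions are
semi-algebraic \cite[8.1.8]{BCR}.

\subsection{Constructible sets}

By a {\bf graph} we mean a finite cell complex of dimension at most $1$,
from which some vertices may have been removed. Its edges are oriented
open intervals. Thus $\RR$ is a single edge, $[0,1]$ has one edge and two
vertices, and $\PP$ has the edge $\RR$ and the vertex $\infty$. The
{\bf half-branches} at a vertex are the ends of edges attached to it. A
point of an edge has two half-branches, its two sides. A property holds
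{\bf along} a half-branch at $a$ if it holds at all points $b\neq a$ of
that half-branch which are close enough to $a$.

A subset of a graph is {\bf small} if it is finite. There is one
exception: when $A=\cO(\RR)$, small means closed and discrete. So the
zero set of a non-zero element of $A$ is always small. A set is
{\bf constructible} if its boundary is small. The constructible sets form
a boolean algebra, and the closed ones form a scaled lattice of dimension
at most $1$ in the sense of \cite{Dar06}.

Let $\bS(X)$ be the structure with one sort for the points of $X$ and one
for its constructible subsets. Its language consists of membership, a
constant for each vertex, and the order of each edge. One can say in
$\bS(X)$ that a set contains the points along a given half-branch.

\begin{fact}\label{fact:rabin}
For every graph $X$, and for either meaning of ``small'' when $X=\RR$,
the theory of $\bS(X)$ is decidable.
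\end{fact}

\begin{proof}
Rabin \cite[\S2]{Rab69} proved that the monadic theory of $([0,1],<)$ is
decidable when set variables range over $F_\sigma$ sets. Place the edges
of $X$ in $[0,1]$ as disjoint open intervals, and its vertices as further
points. All such placements are isomorphic. Constructible sets become
$F_\sigma$ sets. They form a definable class, since ``closed and
discrete'' is expressible, and a set is finite if and only if it is
closed and discrete in $[0,1]$.
\end{proof}

\subsection{Local formulas}

The local parameter at $a\in X$ is $t_a=z-a$, and $t_\infty=-1/z$. A
half-branch at $a$ is labelled $+$ or $-$ according to the sign of $t_a$
on it. Let $A_a$ be the ring of convergent power series in $t_a$ if
$A=\cO(X)$, and of algebraic power series in $t_a$ if $A=\cN(X)$. This is
a henselian discrete valuation ring with residue field $\RR$. We use the
same letter for a function and for its germs. For $h\in A_a$ let
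$\ord h$ be its order and $\lc h$ its leading coefficient, with
$\ord0=\infty$ and $\lc0=0$.

A {\bf local formula} $\theta(\bar x)$ is a boolean combination of
conditions
\[
\alpha\bigl(\lc P_1(\bar x),\dots,\lc P_m(\bar x)\bigr)
\qquad\hbox{and}\qquad
\lambda\bigl(\ord P_1(\bar x),\dots,\ord P_m(\bar x)\bigr).
\]
Here $P_i\in\ZZ[\bar x]$, $\alpha$ is a formula of the ordered field
$\RR$, and $\lambda$ is a formula of the ordered group $\ZZ$ with
$\infty$ adjoined. Neither $\alpha$ nor $\lambda$ has parameters. A local
formula is true or false of each tuple of germs in $A_a$. For $\bar f\in
A^n$, its {\bf truth set} is
\[
\tr{\theta(\bar f)}=\{a\in X:\theta\hbox{ holds of the germ of $\bar f$ at }a\}.
\]

\begin{fact}\label{fact:pas}
From a local formula $\theta(\bar x,y)$ one can compute a local formula
$\theta^\exists(\bar x)$, independent of $X$, $A$ and $a$, such that for
all $\bar h\in A_a^n$:
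\[
\theta^\exists(\bar h)\iff\hbox{there is $g\in A_a$ with }\theta(\bar h,g).
\]
\end{fact}

\begin{proof}
By Pas's theorem \cite[Theorem 4.1]{Pas89}, the three-sorted theory of
henselian valued fields of residue characteristic zero with an angular
component map eliminates the quantifiers over the field sort. The
fraction field of $A_a$ is a model, with $\lc$ as angular component.
Apply the theorem to $\exists y\,(\ord y\geq0\wedge\theta)$. No symbol
links the residue field to the value group, so the result is equivalent
to a local formula. The theory is recursively axiomatized, so this
formula can be found by searching through proofs.
\end{proof}

\subsection{Convex sets and their sections}

A set $W\subseteq X\times\RR$ has a fibre $\{s:(b,s)\in W\}$ over each
$b\in X$. A {\bf section} of $W$ is a function whose graph lies in $W$.
Convex fibres will come from Thom's lemma \cite[2.5.4]{BCR}.

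\begin{fact}\label{fact:thom}
Let $R$ be real closed, and let a finite family in $R[Y]$ be closed under
differentiation. Then the set of $y\in R$ at which its members take
prescribed signs in $\{-,0,+\}$ is convex.
\end{fact}

\begin{lem}\label{lem:patch}
Let $X$ be a semi-algebraic set of dimension at most $1$ over a real
closed field $R$, and let $W\subseteq X\times R$ be semi-algebraic with
convex fibres. Assume that near each $a\in X$ we are given a continuous
semi-algebraic section $g_a$ of $W$. Then for every finite $Z\subseteq X$
there is a continuous semi-algebraic section of $W$ on $X$ which agrees
with $g_a$ near $a$ for each $a\in Z$.
\end{lem}

\begin{proof}
Take any semi-algebraic section $s$. It is continuous outside a finite
set $Z'\supseteq Z$. For $a\in Z'$ choose pairwise disjoint open
semi-algebraic neighbourhoods $U_a$ on which $g_a$ is defined. Choose
continuous semi-algebraic functions $\mu_a\colon X\to[0,1]$, equal to $1$
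near $a$, with closed support inside $U_a$. On each $U_a$ replace $s$ by
$\mu_ag_a+(1-\mu_a)s$.
\end{proof}

\begin{lem}\label{lem:approx}
Let $X$ and $A$ be as in Example~\ref{ex:an}.
\begin{enumerate}
\item Let $Z\subseteq X$ be small. For $a\in Z$ let $g_a\in A_a$ and let
$N_a\geq1$ be an integer. There are $u,w\in A$ such that $w$ has no zero
outside $Z$, and both $u-g_a$ and $w$ have order at least $N_a$ at each
$a\in Z$.
\item Let $W\subseteq X\times\RR$ be open with non-empty convex fibres.
If $A=\cN(\RR)$, assume also that $W$ is semi-algebraic. Then $W$ has a
section in $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B\subseteq A$ be the ring of rational functions with no pole on $X$.

(1) If $Z$ is finite, the Chinese remainder theorem gives $u\in B$. For
$w$ take a product of powers of the functions $(z-a)^2/(1+z^2)$, using
$1/(1+z^2)$ for $a=\infty$. If $Z$ is infinite then $A=\cO(\RR)$, and $Z$
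is closed and discrete in $\CC$. There are entire functions $U$ with the
prescribed jets on $Z$, and $V$ vanishing exactly on $Z$ to the
prescribed orders \cite[15.11, 15.13]{Rud}. Take $u={\rm Re}\,U$ and
$w=|V|^2$ on $\RR$.

(2) Since $W$ is open, it has constant sections locally. A partition of
unity gives a continuous section $k_0$. If $A=\cN(\RR)$ we use
Lemma~\ref{lem:patch} instead, so that $k_0$ is semi-algebraic.

If $X$ is compact, every function uniformly close to $k_0$ is a section,
and $B$ contains one by the Stone--Weierstrass theorem. If $X=\RR$, let
$\varepsilon(b)$ be the minimum of $1$ and the distance from $(b,k_0(b))$
to the complement of $W$. This function is continuous and positive, and
every $k$ with $|k-k_0|<\varepsilon$ is a section. Carleman's theorem
\cite{Car27} provides such a $k$ in $\cO(\RR)$. When $k_0$ and
$\varepsilon$ are semi-algebraic, Efroymson's theorem \cite[8.8.4]{BCR}
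provides one in $\cN(\RR)$.
\end{proof}

\section{Local finiteness}
\label{sec:finite}

Orders and leading coefficients take infinitely many values. We show here
that outside a small set a finite amount of information is enough.

Let $\cP\subseteq\ZZ[\bar x]$ be finite. A tuple $\bar h\in A_a^n$ is
{\bf $\cP$-plain} if each $P(\bar h)$, for $P\in\cP$, is zero or a unit
of $A_a$. Its {\bf sign vector} is then $(\sgn P(\bar h(a)))_{P\in\cP}$.
We call $\cP$ {\bf adequate} for a local formula $\theta$ if:
\begin{itemize}
\item $\cP$ contains the polynomials occurring in $\theta$;
\item on $\cP$-plain tuples, the truth value of $\theta$ depends only on
the sign vector.
\end{itemize}
A finite set containing an adequate set is again adequate.

\begin{lem}\label{lem:adequate}
For every local formula one can compute an adequate set.
\end{lem}

\begin{proof}
Let $P_1,\dots,P_m$ occur in $\theta$, and let $\bar h$ be plain for
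them. Then $\ord P_i(\bar h)$ is $0$ or $\infty$, according as
$P_i(\bar h(a))$ is non-zero or zero. So the conditions $\lambda$ are
decided by the signs of the $P_i(\bar h(a))$. Moreover
$\lc P_i(\bar h)=P_i(\bar h(a))$. By Tarski's theorem each formula
$\alpha(P_1(\bar x),\dots,P_m(\bar x))$ is effectively equivalent to a
boolean combination of sign conditions on polynomials in $\ZZ[\bar x]$.
Add these polynomials to the $P_i$.
\end{proof}

\begin{prop}\label{prop:constructible}
For every local formula $\theta$ and every $\bar f\in A^n$, the set
$\tr{\theta(\bar f)}$ is constructible.
\end{prop}

\begin{proof}
Let $\cP$ be adequate for $\theta$. Let $Z$ be the union of the zero sets
of those $P(\bar f)$, $P\in\cP$, which are not identically zero. This set
is small. Outside $Z$ the germ of $\bar f$ is $\cP$-plain and its sign
vector is locally constant. So the boundary of $\tr{\theta(\bar f)}$ lies
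in $Z$.
\end{proof}

\section{Signatures}
\label{sec:signatures}

In this section and the next we fix local formulas
$\theta_1(\bar x,y),\dots,\theta_r(\bar x,y)$. We also fix a finite set
$\cP\subseteq\ZZ[\bar x,y]$ which is adequate for all of them and
{\em closed under $\partial/\partial y$}. Such a set can be computed, by
Lemma~\ref{lem:adequate}.

The {\bf colour} of a tuple $(\bar h,g)\in A_a^{n+1}$ consists of:
\begin{itemize}
\item the truth values of $\theta_1(\bar h,g),\dots,\theta_r(\bar h,g)$;
\item the vector $\sigma^0$ of the signs of the $P(\bar h,g)$, for
$P\in\cP$, at the point $a$;
\item the vectors $\sigma^+$ and $\sigma^-$ of their signs for small
positive and small negative values of $t_a$.
\end{itemize}
Let $\Col$ be the finite set of all formally possible such data. We write
$\sigma^0_\kappa,\sigma^+_\kappa,\sigma^-_\kappa$ for the vectors of
$\kappa\in\Col$. The colour $\kappa$ is {\bf plain} if these three
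vectors are equal, and their common value is then its sign vector.

A non-zero germ of order $e$ and leading coefficient $\ell$ has the sign
of $\ell$ on the right and that of $(-1)^e\ell$ on the left. It vanishes
at $a$ if and only if $e>0$. This gives the following two properties, the
second by adequacy.
\begin{description}
\item[C1:] The colour of $(\bar h,g)$ depends only on the orders and
leading coefficients of the $P(\bar h,g)$, $P\in\cP$. Having colour
$\kappa$ is expressed by a computable local formula
$\chi_\kappa(\bar x,y)$.
\item[C2:] A tuple has a plain colour if and only if it is $\cP$-plain.
Two such tuples with the same sign vector have the same colour.
\end{description}

Let $\bar f\in A^n$. A {\bf signature over $\bar f$} is a map
$c\colon X\to\Col$ such that:
\begin{description}
\item[S1:] Each set $c^{-1}(\kappa)$ is constructible.
\item[S2:] For each $a\in X$ there is $g_a\in A_a$ such that
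$(\bar f,g_a)$ has colour $c(a)$ at $a$. Equivalently,
$c^{-1}(\kappa)\subseteq\tr{\chi_\kappa^\exists(\bar f)}$ for every
$\kappa$.
\item[S3:] For each $a\in X$ and each half-branch $\beta$ of $X$ at $a$,
the colour $c(b)$ is plain with sign vector $\sigma^\beta_{c(a)}$ for $b$
along $\beta$.
\end{description}

For $g\in A$, let $c_g(a)$ be the colour of $(\bar f,g)$ at $a$.

\begin{prop}\label{prop:necessary}
For every $g\in A$, the map $c_g$ is a signature over $\bar f$.
\end{prop}

\begin{proof}
S1 follows from C1 and Proposition~\ref{prop:constructible}, and S2 is
clear. Along a half-branch $\beta$ at $a$, each $P(\bar f,g)$ has the
constant sign $\sigma^\beta_{c_g(a)}(P)$. This gives S3.
\end{proof}

Conversely, a germ which has the right colour at one point has the right
colours nearby.

\begin{lem}\label{lem:local}
Let $c$ be a signature over $\bar f$, and let $g\in A_a$ be such that
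$(\bar f,g)$ has colour $c(a)$ at $a$. Then $(\bar f,g)$ has colour
$c(b)$ at every point $b$ of some neighbourhood of $a$ in $X$.
\end{lem}

\begin{proof}
Let $b$ be along a half-branch $\beta$ at $a$. The colour of $(\bar f,g)$
at $b$ is plain, with sign vector $\sigma^\beta_{c(a)}$. By S3 the same is
true of $c(b)$, and by S2 $c(b)$ is the colour of some tuple of germs at
$b$. The two colours are equal by C2.
\end{proof}

\section{Primitive extensions}
\label{sec:primitive}

An extension of the tuple $\bar f$ by a single function will be called
{\bf primitive}. The aim of this section is to show that every signature
comes from such an extension.

\begin{thm}\label{thm:realize}
Every signature over $\bar f$ is equal to $c_g$ for some $g\in A$.
\end{thm}

Fix a signature $c$ over $\bar f$, and germs $g_a$ as in S2. By
Lemma~\ref{lem:local}, $g_a$ is defined on an open neighbourhood $U_a$ of
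$a$ in $X$ on which $(\bar f,g_a)$ has the colours prescribed by $c$. For
$b\in X$ let
\[
T(b)=\bigl\{y\in\RR:\sgn P(\bar f(b),y)=\sigma^0_{c(b)}(P)
\hbox{ for all }P\in\cP\bigr\}.
\]
This set contains $g_b(b)$. It is convex by Fact~\ref{fact:thom}, because
$\cP$ is closed under $\partial/\partial y$.

Consider the set of those $P\in\cP$ for which the germ $P(\bar f,g_a)$ is
zero at $a$. It equals $\{P:\sigma^+_{c(a)}(P)=0\}$. It is a locally
constant function of $a$, because $g_a$ realizes $c$ on $U_a$ and an
analytic germ which vanishes on one side is zero. Since $X$ is connected,
this set does not depend on $a$. We denote it by $\cP_0$.

We say that $c$ is {\bf algebraic} if $P(\bar f,Y)$ is a non-zero element
of $A[Y]$ for some $P\in\cP_0$, and {\bf generic} otherwise.
Theorem~\ref{thm:realize} is the conjunction of the next two
propositions.

\begin{prop}\label{prop:algebraic}
If $c$ is algebraic then $c=c_g$ for some $g\in A$.
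\end{prop}

\begin{proof}
Take $P\in\cP_0$ with $P(\bar f,Y)\neq0$. We claim that for each $a$ the
germ $g_a$ is the only $g'\in A_a$ such that $(\bar f,g')$ has colour
$c(a)$.

Let $g'$ be such a germ, and let $b$ be along a half-branch of $X$ at
$a$. By Lemma~\ref{lem:local}, both $g_a(b)$ and $g'(b)$ belong to
$T(b)$. The leading coefficient of $P(\bar f,Y)$ is a non-zero element of
$A$, so it does not vanish at $b$. Since $\sigma^0_{c(b)}(P)=0$, the set
$T(b)$ consists of roots of the non-zero polynomial $P(\bar f(b),Y)$.
Being finite and convex, it is a single point. Thus $g'$ and $g_a$ agree
along the half-branch, and $g'=g_a$.

By the claim, the germ of $g_a$ at any $b\in U_a$ is $g_b$. So the
functions $g_a$ glue to an analytic function $g$ on $X$, and $c_g=c$. If
$A=\cN(X)$ then the germs of $g$ are algebraic over $\RR(z)$. As $X$ is
connected, $g$ is algebraic too.
\end{proof}

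\begin{prop}\label{prop:generic}
If $c$ is generic then $c=c_g$ for some $g\in A$.
\end{prop}

\begin{proof}
Let $Z$ be the set of points where $c$ is not plain. It is constructible
by S1 and has no accumulation point in $X$ by S3, so it is small. By S3
again, $b\mapsto\sigma^0_{c(b)}$ is locally constant outside $Z$. For
$b\notin Z$ we have $\sigma^0_{c(b)}(P)=0$ if and only if $P\in\cP_0$.

For $a\in Z$ choose an integer $N_a\geq1$ greater than the order of
$P(\bar f,g_a)$ at $a$, for all $P\in\cP\setminus\cP_0$. Let $u,w\in A$
be given by Lemma~\ref{lem:approx}(1). We look for $g$ in the form
$u+wk$. Let
\[
W=(Z\times\RR)\cup\bigl\{(b,s):b\notin Z\hbox{ and }u(b)+w(b)s\in T(b)\bigr\}.
\]
The fibres of $W$ are non-empty and convex, since $w(b)\neq0$ for
$b\notin Z$. If $A=\cN(\RR)$ then $W$ is semi-algebraic.
\smallskip

Let us check that $W$ is open. Since $c$ is generic, the conditions on
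the $P\in\cP_0$ in the definition of $T(b)$ hold for every $y$. For
$b\notin Z$ the remaining conditions are strict inequalities, whose
directions are locally constant. So $W$ is open over $X\setminus Z$.

Now let $a\in Z$, $s_0\in\RR$ and $P\in\cP\setminus\cP_0$. Write $t=t_a$,
and let $e$ and $\ell$ be the order and the leading coefficient of
$P(\bar f,g_a)$. Both $u-g_a$ and $w$ are divisible by $t^{N_a}$, and
$N_a>e$. Therefore
\begin{equation}\label{eq:taylor}
P(\bar f,u+ws)=t^e\bigl(\ell+t\,H(t,s)\bigr),
\end{equation}
where $H$ is a polynomial in $s$ with coefficients in $A_a$. For $(t,s)$
close to $(0,s_0)$ and $t\neq0$, the right-hand side has the sign of
$\ell t^e$. This sign is $\sigma^\pm_{c(a)}(P)$, according to the sign of
$t$. By S3 it equals $\sigma^0_{c(b)}(P)$, where $b\in X$ is the point
with parameter $t$. Hence $W$ is a neighbourhood of $(a,s_0)$.
\smallskip

By Lemma~\ref{lem:approx}(2), $W$ has a section $k\in A$. Let $g=u+wk$.
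For $P\in\cP_0$ we have $P(\bar f,g)=0$, because $P(\bar f,Y)=0$.

Let $a\in Z$. Substituting $k$ for $s$ in (\ref{eq:taylor}), we see that
for $P\notin\cP_0$ the germs $P(\bar f,g)$ and $P(\bar f,g_a)$ have the
same order and the same leading coefficient. So $c_g(a)=c(a)$ by C1.

Let $b\notin Z$. Then $g(b)\in T(b)$, so $P(\bar f,g)$ is a unit at $b$
for every $P\notin\cP_0$. Thus $(\bar f,g)$ is $\cP$-plain at $b$, with
sign vector $\sigma^0_{c(b)}$. So is $(\bar f,g_b)$, and $c_g(b)=c(b)$ by
C2.
\end{proof}

\section{Elimination of quantifiers}
\label{sec:elim}

\begin{thm}\label{thm:elim}
From a formula $\varphi(\bar x)$ of the language of rings one can compute
local formulas $\theta_1(\bar x),\dots,\theta_r(\bar x)$ and a formula
$\Phi(Y_1,\dots,Y_r)$ of the language of $\bS(X)$ such that, for all
$\bar f\in A^n$,
\[
A\models\varphi(\bar f)\iff
\bS(X)\models\Phi\bigl(\tr{\theta_1(\bar f)},\dots,\tr{\theta_r(\bar f)}\bigr).
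\]
These formulas are the same for $A=\cO(X)$ and for $A=\cN(X)$.
\end{thm}

\begin{proof}
We argue by induction on $\varphi$. An equation $P(\bar x)=0$ says that
the truth set of ``$\ord P(\bar x)=\infty$'' is $X$. Boolean connectives
cause no difficulty.

Let $\varphi$ be $\exists y\,\psi(\bar x,y)$. By induction $\psi$
corresponds to local formulas $\theta_1,\dots,\theta_r$ and a formula
$\Psi$. Compute $\cP$, $\Col$ and the $\chi_\kappa$ as in
Section~\ref{sec:signatures}. Let $\Col_i$ be the set of colours which
declare $\theta_i$ true. For $g\in A$ we have
$\tr{\theta_i(\bar f,g)}=c_g^{-1}(\Col_i)$. By
Proposition~\ref{prop:necessary} and Theorem~\ref{thm:realize}, the maps
$c_g$ are exactly the signatures over $\bar f$.

Hence $A\models\varphi(\bar f)$ if and only if there is a partition of
$X$ into constructible sets $(Y_\kappa)_{\kappa\in\Col}$, possibly empty,
such that:
\begin{itemize}
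\item $Y_\kappa\subseteq\tr{\chi_\kappa^\exists(\bar f)}$ for every
$\kappa$;
\item for $a\in Y_\kappa$, the points along each half-branch $\beta$ at
$a$ lie in the union of the $Y_{\kappa'}$ such that $\kappa'$ is plain
with sign vector $\sigma^\beta_\kappa$;
\item $\Psi\bigl(\bigcup_{\kappa\in\Col_1}Y_\kappa,\dots,
\bigcup_{\kappa\in\Col_r}Y_\kappa\bigr)$ holds.
\end{itemize}
This is a formula of $\bS(X)$ applied to the truth sets of the local
formulas $\chi_\kappa^\exists$. No step of its construction depends on
the choice of $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:an}]
An $\cL_X$-sentence has the form $\varphi(\bar f)$, where $\bar f$ is a
tuple in $\QQ(z)$. Compute $\theta_1,\dots,\theta_r$ and $\Phi$ by
Theorem~\ref{thm:elim}, and a set $\cP$ adequate for all the $\theta_i$.

The non-zero functions $P(\bar f)$, $P\in\cP$, have finitely many zeros
$a_1<\dots<a_q$ on the edge of $X$. These are real algebraic numbers and
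can be computed. The truth values of the $\theta_i$ are constant on each
of the $q+1$ remaining intervals, where we pick a rational point. At each
$a_j$, at each of these rational points and at each vertex, we can compute
the orders and the (real algebraic) leading coefficients of the
$P(\bar f)$. The decision procedures of Tarski and Presburger then give
the truth values of the $\theta_i$.

We thus know which vertices, which $a_j$ and which intervals make up each
truth set. This finite pattern determines the tuple of truth sets up to an
increasing bijection of the edge, and such a bijection induces an
automorphism of $\bS(X)$. So $\varphi(\bar f)$ holds if and only if
$\bS(X)$ satisfies the sentence saying that some sets with this pattern
satisfy $\Phi$. We conclude by Fact~\ref{fact:rabin}.
\end{proof}

\begin{cor}\label{cor:h10}
The field of real meromorphic functions on $\RR$ is decidable. If
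$D\subseteq\CC$ is the real line, the segment $[0,1]$ or the unit circle,
then $\cH(D)$ and its fraction field are decidable. All this holds with a
constant for the variable $z$. In particular, for each of these rings and
for $\cO(\RR)$, an algorithm decides whether a system of polynomial
equations with coefficients in $\ZZ[z]$ has a solution.
\end{cor}

\begin{proof}
By Weierstrass's theorem the real meromorphic functions on $\RR$ form the
fraction field of $\cO(\RR)$, and a domain interprets its fraction field.
For $D=\RR$ or $[0,1]$ we have $\cH(D)=\cO(D)[i]$, which is interpretable
in $\cO(D)$. The map $(z-i)/(z+i)$ identifies the unit circle with $\PP$,
and its real and imaginary parts are constants of $\cL_{\PP}$.
\end{proof}

\begin{cor}
If $X=[0,1]$ or $\PP$, then $\cN(X)$ is an elementary substructure of
$\cO(X)$.
\end{cor}

\begin{proof}
Both rings have the same structure $\bS(X)$, and a tuple of Nash functions
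has the same truth sets in both. Apply Theorem~\ref{thm:elim}.
\end{proof}

The next statement shows that Huuskonen's theorem has no analogue on the
line.

\begin{cor}
The field of constants is not definable in $\cO(\RR)$, even with the
parameter $z$.
\end{cor}

\begin{proof}
We use Robinson's argument \cite{Rob51}. For a constant $d$, the
condition $f(d)=0$ says that $z-d$ divides $f$. Consider the constants
which are zeros of every $f$ such that $f(0)=0$ and such that
$f(d)=0\Leftrightarrow f(d+1)=0$ for all constants $d$. These are exactly
the integers, as $\sin\pi z$ shows. If the constants were definable then
$\ZZ$ would be too, contradicting Theorem~\ref{thm:an}.
\end{proof}

\begin{rem}
Theorem~\ref{thm:an} cannot be extended to $\cO(\RR^n)$ for $n\geq2$, for
a familiar reason going back to \cite{Grz51}. The zero set of $f$ is
contained in that of $g$ if and only if $f^2+g^2+h^2$ is a non-unit
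whenever $f^2+h^2$ is one. So the ring interprets its lattice of zero
sets. Given a finite simple graph, choose lines in general position in a
plane, one for each vertex. Let $F$ be their union, and let $E$ be the
set of those crossing points which correspond to edges. The lines are the
maximal join-irreducible zero sets inside $F$, and two of them are
adjacent when they meet in $E$. Thus all finite graphs are uniformly
interpretable with parameters, and the ring is undecidable.
\end{rem}

\section{Continuous semi-algebraic functions}
\label{sec:sa}

We now prove Theorem~\ref{thm:sa}. Let $R$ be real closed, let $X$ be a
semi-algebraic set of dimension at most $1$ over $R$, and let $A=\cC(X)$.
By triangulation we may assume that $X$ is a graph whose edges are
intervals of $R$. Small means finite, so the constructible sets are the
semi-algebraic ones.

The theory of $\bS(X)$ depends on the graph but not on $R$. Indeed a
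constructible set is described by finitely many points and a finite
pattern. So the increasing bijections between finite subsets of the edges
give a back-and-forth system between the structures over any two real
closed fields. Fact~\ref{fact:rabin} therefore applies.

\subsection{Germs and local formulas}

Number the half-branches at each vertex, and label those at a point of an
edge by $\pm$. The {\bf type} of a point is the point itself if it is a
vertex. All the other points share one further type. Parametrize each
half-branch semi-algebraically by small $t>0$.

The germs of semi-algebraic functions along a half-branch form the field
of algebraic Puiseux series over $R$ \cite[\S3.3]{BPR}. It is henselian,
with residue field $R$, value group $\QQ$ and angular component $\lc$.
Let $V$ be its valuation ring. An element of the ring $A_a$ of germs at
$a$ is given by a value $h(a)\in R$ and, for each half-branch $\beta$ at
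$a$, an element $h_\beta\in V$ with residue $h(a)$.

A {\bf local formula} now consists, for each type, of a boolean
combination of:
\begin{itemize}
\item formulas of the ordered field $R$ in the values $\bar x(a)$ and the
$\lc P_i(\bar x_\beta)$;
\item formulas of the ordered group $\QQ$, with $\infty$ adjoined, in the
$\ord P_i(\bar x_\beta)$.
\end{itemize}
Here $P_i\in\ZZ[\bar x]$, and $\beta$ ranges over the half-branches at a
point of that type.

\begin{lem}\label{lem:pas2}
Fact~\ref{fact:pas} holds for these local formulas, uniformly in $R$.
\end{lem}

\begin{proof}
Fix a type, and let the $P_i(\bar x,y)$ be the polynomials in $\theta$.
Introduce variables $\eta$ and $\xi_{i\beta}$ in the residue field, and
$\gamma_{i\beta}$ in the value group with $\infty$. Let $\theta'$ be
obtained from $\theta$ by putting them in place of $y(a)$,
$\lc P_i(\bar x_\beta,y_\beta)$ and $\ord P_i(\bar x_\beta,y_\beta)$
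respectively. Then $\exists y\,\theta$ says that these variables can be
chosen so that $\theta'$ holds and, for each $\beta$ separately,
\[
\exists y_\beta\in V\ \Bigl(y_\beta\hbox{ has residue }\eta\ \wedge\
\bigwedge_i\bigl(\lc P_i(\bar x_\beta,y_\beta)=\xi_{i\beta}\wedge
\ord P_i(\bar x_\beta,y_\beta)=\gamma_{i\beta}\bigr)\Bigr).
\]
Pas's theorem removes the quantifier from each of these conditions. What
remains is a boolean combination of residue field formulas and value group
formulas, under existential quantifiers over these two sorts. In
disjunctive normal form the quantifiers separate, and we obtain a local
formula.
\end{proof}

\subsection{Signatures}

Plain tuples and adequate sets are defined as in
Section~\ref{sec:finite}, except that the truth value on plain tuples may
also depend on the type of the point. For a plain tuple, each
$\ord P(\bar h_\beta)$ is $0$ or $\infty$, and
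$\lc P(\bar h_\beta)=P(\bar h(a))$. So the proof of
Lemma~\ref{lem:adequate} is unchanged. A tuple $\bar f\in A^n$ is
$\cP$-plain outside the boundaries of the zero sets of the $P(\bar f)$,
which are finite. So truth sets are constructible.

The colour of a tuple at $a$ now consists of the type of $a$, the truth
values of the $\theta_i$, the sign vector $\sigma^0$ at $a$, and a sign
vector $\sigma^\beta$ for each half-branch $\beta$ at $a$. It is plain if
all these vectors are equal. As before, having a given colour is expressed
by a computable local formula, and C2 holds for tuples at points of the
same type. Signatures are defined by S1, S2 and S3.
Proposition~\ref{prop:necessary} and Lemma~\ref{lem:local} hold with the
same proofs, since the latter only compares colours at the same point.

\begin{prop}\label{prop:realize2}
Every signature $c$ over $\bar f\in\cC(X)^n$ is equal to $c_g$ for some
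$g\in\cC(X)$.
\end{prop}

\begin{proof}
Define $T(b)\subseteq R$ as in Section~\ref{sec:primitive}, and let
$W=\{(b,y):y\in T(b)\}$. This set is semi-algebraic by S1. Its fibres are
convex by Fact~\ref{fact:thom}. By Lemma~\ref{lem:local}, the germs $g_a$
given by S2 are continuous local sections of $W$.

The set $Z$ of points where $c$ is not plain is finite, by S1 and S3.
Lemma~\ref{lem:patch} gives a section $g\in\cC(X)$ of $W$ which agrees
with $g_a$ near each $a\in Z$. So $c_g=c$ on $Z$.

Let $b\notin Z$. By S3 the vector $\sigma^0_{c(b')}$ is constant for $b'$
near $b$. Since $g$ is a section of $W$, each $P(\bar f,g)$ has the
constant sign $\sigma^0_{c(b)}(P)$ near $b$. Thus $(\bar f,g)$ is
$\cP$-plain at $b$, with the same sign vector as $(\bar f,g_b)$. By C2,
$c_g(b)=c(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sa}]
An equation $P(\bar x)=0$ says that the truth set of
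``$P(\bar x(a))=0$'' is $X$. With Lemma~\ref{lem:pas2} and
Proposition~\ref{prop:realize2}, the induction in the proof of
Theorem~\ref{thm:elim} goes through word for word.

For a sentence $\varphi$, the resulting local formulas have no free
variables. At each type their truth values can be computed in the theories
of real closed fields and of divisible ordered abelian groups. So their
truth sets are known unions of vertices and edges, and $\varphi$ is
equivalent to a computable sentence about $\bS(X)$. We conclude by
Fact~\ref{fact:rabin}.
\end{proof}

\begin{rem}
Nothing in this algorithm depends on $R$. So the complete theory of
$\cC(X)$ depends only on the graph underlying $X$.
\end{rem}

\end{document}
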